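# A Smith inequality for Khovanov–Rozansky homology

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the mod $p$ $\mathfrak{sl}_N$ homology of a $p$-periodic link is at least as large as that of its quotient, for every $N$, every prime $p$, and every colouring by exterior powers. The same holds for reduced HOMFLY-PT homology of knots. We also determine the limit of the localization spectral sequence. For $N>p$ it is not, in general, the annular homology of the quotient.

## 1. Introduction

Let $p$ be a prime, $k=\mathbb F_p$, and $C_p=\langle\tau\rangle$ the cyclic group of order $p$. An oriented link $\tilde L\subset S^3$ is *$p$-periodic* if it is invariant under a rotation of order $p$ about an axis disjoint from it. Its quotient $L$ lies in a solid torus. Components may be coloured, invariantly, by exterior powers. Write $KR_N$ for unreduced $\mathfrak{sl}_N$ Khovanov–Rozansky homology over $k$.

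The problem is whether the analogue of Smith's inequality holds: $\dim KR_N(\tilde L)\ge\dim KR_N(L)$.

### Previous results

- For $N=2$ and all $p$, this was proved by Stoffregen–Zhang [SZ] and Borodzik–Politarczyk–Silvero [BPS], after partial results of Cornish [C] and Zhang [Z]. Their spectral sequence converges to the annular Khovanov homology of $L$. Both proofs use the Lipshitz–Sarkar homotopy type.
- For general $N$, Borodzik–Politarczyk–Yozgyur [BPY] constructed the $C_p$-action on $KR_N(\tilde L)$.
- For symplectic Khovanov homology, the inequality is due to Seidel–Smith [SS] for $p=2$ and to Bao–Lawson–Mak [BLM] for odd $p$.
- Alishahi–Hendricks–Mak [AHM] recently proved it for $p=2$ in Manolescu's symplectic $\mathfrak{sl}_N$ theory, whose agreement with $KR_N$ is conjectural.

To my knowledge, the inequality for $KR_N$ itself was open for every $N\ge3$ and every $p$, as was its HOMFLY-PT analogue.

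### New results

In §3 we define a homology $H(L;J)$ for each $N\times N$ matrix $J$. An essential circle labelled $a$ is evaluated as $\Lambda^a k^N$, and a dot acts by $J$. For the nilpotent Jordan block $J_N$ one gets $KR_N(L)$. For $J=0$ one gets the mod $p$ version of annular Khovanov–Rozansky homology.

**Theorem A.** *Let $\tilde L$ be a coloured $p$-periodic link with quotient $L$. In every degree, the Tate cohomology of $C_p$ acting on the $\mathfrak{sl}_N$ complex of $\tilde L$ is isomorphic to the total homology $H(L;J_N^{\,p})$. Thus there is a spectral sequence*
$$KR_N(\tilde L)\otimes\hat H^*(C_p;k)\ \Longrightarrow\ H(L;J_N^{\,p})\otimes\hat H^*(C_p;k).$$
*Moreover,*
$$\dim KR_N(\tilde L)\ \ge\ \dim H(L;J_N^{\,p})\ \ge\ \dim KR_N(L).$$

By iteration, the outer inequality holds for every period $p^r$. If $N\le p$ then $J_N^{\,p}=0$, so the limit is annular homology, as it is for $N=2$. For $N>p$, annular homology can be too large to be the limit (Example 3.4).

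**Theorem B.** *If $\tilde K$ is a $p$-periodic knot with quotient $K$, then reduced HOMFLY-PT homology over $k$ satisfies $\dim\overline{HHH}(\tilde K)\ge\dim\overline{HHH}(K)$.*

### Method

We use the idea of Lobb and Watson [LW]. They perturb Khovanov's differential by $1+\tau$ and introduce a second filtration, in which an off-axis crossing has weight $\frac12$. The ordinary filtration sees the homology of the link. The second sees a complex of symmetric resolutions.

We do the same with weight $\frac1p$ and identify the complex of symmetric resolutions (§3). The main difficulty is to show that there are no further differentials. For this we construct a space whose sheaf cohomology is $\mathfrak{sl}_N$ homology (§4), and apply Smith theory to it (§5).

Evaluating annular webs on a vector space with an operator is due, in characteristic zero, to Queffelec–Rose–Sartori [QRS]. Our use of cyclic tensor powers follows Lipshitz–Treumann [LT] and Treumann [Tr]. The space in §4 was suggested by Laumon's sheaves [La] and by the monodromic model for HOMFLY-PT homology [BT].

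## 2. Webs and traces

Let $R=k[x_1,\dots,x_n]$ and $W=S_n$. For a composition $\lambda$ of $n$, let $R^\lambda$ be the ring of polynomials symmetric in each block. Let $\Delta_\lambda$ be the product of the Vandermonde determinants of the blocks, and put $\Delta=\Delta_{(n)}$.

A braid-like web determines a tensor product of induction and restriction bimodules between the rings $R^\lambda$. We use the word *web* for direct sums of these. We write $uv$ for the tensor product, $1_\lambda$ for $R^\lambda$, and $\operatorname{Hom}$ for all bimodule maps. Quantum grading shifts are suppressed.

A *Bott–Samelson bimodule* is a direct sum of products of the $B_s=R\otimes_{R^s}R$, where $s$ runs over simple reflections. We write $1$ for $R$.

A **trace** is an additive functor $\Phi$ on the webs from $\lambda$ to $\lambda$, for each $\lambda$, with natural *rotation* isomorphisms $\sigma_{u,v}:\Phi(uv)\to\Phi(vu)$. These satisfy $\sigma_{1_\lambda,u}=\mathrm{id}$ and
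$$\sigma_{u,vw}=\sigma_{wu,v}\,\sigma_{uv,w}.\tag{1}$$

Rotation of the last factor gives an action of $C_p$ on $\Phi(u^p)$. Then $u\mapsto\hat H^j(C_p;\Phi(u^p))$ is again a trace. It is additive because the mixed terms of $(f+g)^{\otimes p}$ form free orbits, and so induce zero on Tate cohomology.

We use three known results about foams.

**(F1)** [RW] The planar closure of a web has a state space, free over $\mathbb Z[c_1,\dots,c_N]$ and functorial for foams. It pairs perfectly with the state space of the reflected web. Its rank is the MOY evaluation at $q=1$. The associativity, digon and square isomorphisms hold integrally.

Write $F^{eq}(u)$ for the reduction mod $p$, a module over $\mathcal O=k[c_1,\dots,c_N]$. Write $F_N(u)$ for its specialization at $c_i=0$. A circle labelled $a$ gives the equivariant cohomology of the Grassmannian $Gr(a,N)$. We use its standard identification with $\Lambda^aV^{eq}$, where
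$$V^{eq}=\mathcal O[x]/(x^N+c_1x^{N-1}+\dots+c_N).$$
This identification is linear over symmetric polynomials and sends $1$ to $1\wedge x\wedge\dots\wedge x^{a-1}$.

**(F2)** [KRW] Over $\mathbb Q$, braid-like foams, modulo the relations valid for all $N$, are the same as bimodule maps. Elementary foams correspond to multiplication by polynomials, associativity isomorphisms, and the structure maps of the Frobenius extensions $R^\nu\subset R^\lambda$. All of these maps are defined over $\mathbb Z$.

**(F3)** ([QR2, Lemma 5.2]; see also [KRW].) For each web $u$ from $\lambda$ to $\lambda$, there are sums $C,C'$ of identity webs such that $u\oplus C$ is carried to $C'$ by rotations and the isomorphisms in (F1).

Thus $\Phi(u)\oplus\Phi(C)\cong\Phi(C')$, naturally in the trace $\Phi$. We call this the **circle principle**. In particular, a map of traces that is bijective, or surjective, on all the $1_\lambda$ is so on all webs.

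Two examples of traces are $HH_0(R^\lambda;u)$, with rotation $m\otimes m'\mapsto m'\otimes m$, and $\operatorname{Hom}(1_\lambda,u)$, with rotation given by biadjunction. Regard elements of $\operatorname{Hom}(1_\lambda,u)$ as central elements of $u$. Rotation past one vertex is then
$$m\longmapsto\sum_i a_i\otimes m\,b_i,\tag{2}$$
or the inverse of the mirror image of this formula. Here $a_i,b_i$ are dual bases of $R^\lambda$ over $R^\nu$, and $\sum a_ib_i=\Delta_\nu/\Delta_\lambda$.

**Lemma 2.1.** *$F^{eq}$ and $F_N$ are traces. The map $\mathcal O\otimes\operatorname{Hom}(1_\lambda,u)\to F^{eq}(u)$, $f\mapsto F^{eq}(f)(1)$, is a surjective map of traces. For Bott–Samelson $u$,*
$$F_N(u)=\operatorname{Hom}(1,u)/I_N(u),$$
*where $I_N(u)$ consists of those $f$ with $gf\in(x_1^N,\dots,x_n^N)$ for all $g\in\operatorname{Hom}(u,1)$.*

*Proof.* Over $\mathbb Z$, consider the span of the foams inside $\operatorname{Hom}(1_\lambda,u)$. It is preserved by foams and rotations, and it is everything when $u=1_\lambda$. By (F3) it is always everything. The same argument shows that $\operatorname{Hom}(1_\lambda,u)$ commutes with reduction mod $p$. By biadjunction, both statements hold for every $\operatorname{Hom}(u,v)$. So by (F2), bimodule maps over $k$ act on state spaces.

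The foam $F^{eq}(f)(1)$ is $f$ capped off by nested discs, and rotating $f$ changes this foam by an isotopy. We therefore have a map of traces. It is surjective by the circle principle. The last assertion follows from the perfect pairing and $F_N(1)=R/(x_1^N,\dots,x_n^N)$. ∎

**Lemma 2.2 (recognition).** *Let $\Phi$ be an additive functor from Bott–Samelson bimodules to $k$-vector spaces. Suppose that $\Phi(1)\cong R/(x_1^N,\dots,x_n^N)$ as an $R$-module, with generator $e$, and that $\dim\Phi(u)=\dim F_N(u)$ for all $u$. Then $f\mapsto\Phi(f)e$ induces a natural isomorphism $F_N\cong\Phi$.*

*Proof.* If $\Phi(f)e=0$, then $gf$ kills $e$ for every $g$. So the kernel is contained in $I_N(u)$. By dimension, the kernel equals $I_N(u)$ and the map is onto. ∎

**Periodic diagrams.** There is a bounded complex $X$ of webs from some $\lambda$ to itself such that $F_N(X)$ computes $KR_N(L)$ and $F_N(X^p)$ computes $KR_N(\tilde L)$. The generator $\tau$ acts on the latter by rotation, with Koszul signs.

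If $L$ is a closed braid about the axis, take its Rickard complex. In general, use the standard ladder presentation [QR1, QR2], as follows. Beside each backward-running arc, add a closed forward-running curve labelled $N$; this only shifts the complex. Then fuse the backward edge, labelled $a$, with the $N$-edge into a forward edge labelled $N-a$. The turning points become trivalent vertices. These moves are local, so they lift equivariantly to the cover.

## 3. The two filtrations

### The homology attached to a matrix

Let $\mathfrak g^{reg}$ be the open set of matrices in $\mathfrak g=\mathfrak{gl}_N$ that have a cyclic vector. On an open set with a chosen cyclic vector $v$, pull back $F^{eq}(u)$ along the characteristic polynomial. Glue the choices $v$ and $f(J)v$ by multiplication by $\prod_{i=1}^nf(x_i)$.

This polynomial is symmetric, so it commutes with all bimodule maps and rotations. Its action depends only on $f$ modulo the characteristic polynomial, by the circle principle. We obtain a trace with values in $GL_N$-equivariant vector bundles on $\mathfrak g^{reg}$. Its value on $1_\lambda$ is the trivial bundle with fibre $\Lambda^\lambda k^N=\bigotimes_i\Lambda^{\lambda_i}k^N$.

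Now push forward to $\mathfrak g$. The complement of $\mathfrak g^{reg}$ has codimension at least two, so the value on $1_\lambda$ is still the trivial bundle. By the circle principle, every value is a vector bundle.

Pulling back gives a trace $F_{V,J}$ for any free module $V$ of rank $N$ with an endomorphism $J$. It is functorial in isomorphisms of such pairs, and $F_{V^{eq},x}=F^{eq}$. We abbreviate $F_J=F_{k^N,J}$ and define
$$H(L;J)=H(F_J(X)).$$

The dimension of $H(L;J)$ is conjugation invariant and upper semicontinuous in $J$. Every nilpotent matrix lies in the orbit closure of $J_N$. Hence
$$\dim H(L;J_N^{\,p})\ge\dim H(L;J_N)=\dim KR_N(L).\tag{3}$$

### Symmetric resolutions

**Proposition 3.1.** *For every $j$ there is a natural isomorphism $\hat H^j(C_p;F_N(u^p))\cong F_{J_N^{\,p}}(u)$.*

*Proof.* Note that $\Delta_\lambda^{p-1}\in R^\lambda$. Define a natural additive map
$$\theta:\operatorname{Hom}(1_\lambda,u)\to\hat H^0\big(C_p;\operatorname{Hom}(1_\lambda,u^p)\big),\qquad\theta(f)=\Delta_\lambda^{p-1}f^{\otimes p}.$$

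We first show that $\theta$ commutes with rotations. Its target is torsion-free over $R^W$ by the circle principle, so we may tensor with $K=\operatorname{Frac}R^W$. Since $R^\lambda\otimes K$ is separable over $K$, the map
$$\kappa:\operatorname{Hom}(1_\lambda,u)\otimes K\to HH_0(R^\lambda;u)\otimes K,\qquad\kappa(f)=[f(1)\Delta_\lambda/\Delta],$$
is an isomorphism. It commutes with rotations by (2). We have $\kappa(\theta f)=\Delta^{p-1}\kappa(f)^{\otimes p}$, and $\Delta^{p-1}\in R^W$. Finally, $m\mapsto m^{\otimes p}$ is an additive map from $HH_0(u)$ to $\hat H^0(C_p;HH_0(u^p))$, and it visibly commutes with rotation on pure tensors. So $\theta$ commutes with rotations.

Gluing foams side by side defines $f^{\otimes p}$ for $f\in F^{eq}(u)$ as well. By Lemma 2.1, the same formula gives an $\mathcal O$-linear map of traces
$$\theta:\operatorname{Fr}^*F^{eq}(u)\to\hat H^0(C_p;F^{eq}(u^p)),$$
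where $\operatorname{Fr}$ is the Frobenius of $\mathcal O$.

Let $\varphi:\operatorname{Fr}^*V^{eq}\to V^{eq}$ be given by $1\otimes v\mapsto v^p$. It intertwines $1\otimes x$ with $x^p$. It is invertible over $\operatorname{Frac}\mathcal O$, because the generic polynomial is separable. Over this field we therefore have a map of traces
$$\Theta=\theta\circ F(\varphi)^{-1}:F_{V^{eq},\,x^p}(u)\to\hat H^0(C_p;F^{eq}(u^p)).$$

For $u=1_\lambda$ the group acts trivially, and both sides are $\Lambda^\lambda V^{eq}$. The Vandermonde identity in characteristic $p$ gives
$$1\wedge x^p\wedge\dots\wedge x^{p(a-1)}=\Delta_{(a)}^{p-1}\cdot(1\wedge x\wedge\dots\wedge x^{a-1}).$$
So on $1_\lambda$ we have $\theta=\Lambda^\lambda\varphi$ and $\Theta=\mathrm{id}$. By the circle principle, $\Theta$ is defined over $\mathcal O$ and is an isomorphism for every $u$.

Finally, set $c_i=0$ and multiply by a generator of $\hat H^j(C_p;k)$. This gives a map of traces $\hat H^0(C_p;F^{eq}(u^p))\otimes_{\mathcal O}k\to\hat H^j(C_p;F_N(u^p))$. It is bijective on the $1_\lambda$, hence always. ∎

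### The spectral sequences

The Tate bicomplex has a copy of $F_N(X^p)$ in each row $j\in\mathbb Z$. The vertical maps are alternately $1-\tau$ and $1+\tau+\dots+\tau^{p-1}$. For $p=2$ this is the periodic form of the Lobb–Watson differential. Write $\hat H^m(X)$ for its total cohomology.

There are finitely many columns, so both spectral sequences converge. The first begins with $KR_N(\tilde L)$ in every row, and so
$$\dim KR_N(\tilde L)\ge\dim\hat H^m(X).\tag{4}$$
Let $E_r$ be the second, from the filtration by columns. Dividing the column index by $p$ gives the analogue of the Lobb–Watson weight.

**Lemma 3.2.** *$E_{p+1}$ is supported in columns divisible by $p$, and $E_{p+1}^{pi,j}\cong H^i(F_{J_N^{\,p}}(X))$.*

*Proof.* The summands $F_N(X^{i_1}\cdots X^{i_p})$ with non-constant indices are permuted freely. So $E_1$ is supported in the columns $pi$, where by Proposition 3.1 each entry is $F_{J_N^{\,p}}(X^i)$. The first possible differential is $d_p$.

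Let $Z$ be the contractible complex $X^i\xrightarrow{\mathrm{id}}X^i$ in degrees $i,i+1$. Its Tate cohomology vanishes, so its own $d_p$ is an isomorphism. Apply naturality to the chain map $(\mathrm{id},d):Z\to X$. It shows that $d_p$ on column $pi$ is an isomorphism followed by $F_{J_N^{\,p}}(d)$. These two maps therefore have the same rank, and the lemma follows. ∎

**Theorem 3.3.** *For every bounded complex $X$ of webs from $\lambda$ to $\lambda$, we have $E_{p+1}=E_\infty$.*

Theorem A follows from Theorem 3.3, Lemma 3.2, (3) and (4). We prove Theorem 3.3 in the next two sections.

**Example 3.4.** Let $L$ be the closure of the one-crossing 2-braid, so that $\tilde L=T(2,p)$. By (2), the complex $F_J(B_s\to R)$ is equivalent to
$$\Lambda^2k^N\to S^2k^N,\qquad v\wedge w\mapsto Jv\cdot w-v\cdot Jw.$$
If $J$ is nilpotent with blocks of sizes $N_r$, its homology has dimension $N+2\sum_{r<s}\min(N_r,N_s)$. For $J=J_N^3$ this is $3N$ if $3\mid N$, and $3N-2$ otherwise. These are exactly the known dimensions of $KR_N$ of the trefoil over $\mathbb F_3$. Annular homology has dimension $N^2$, which is larger for all $N\ge4$.

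## 4. A space that computes $\mathfrak{sl}_N$ homology

### Sheaves on $GL_n$

Let $G=GL_n(\mathbb C)$, with upper triangular subgroup $B$ and unipotent radical $U$. Sheaves are sheaves of $k$-vector spaces in the classical topology, possibly with infinite-dimensional stalks. We use base change and the Künneth formula for compact supports freely [KS]. Convolution is $\mathcal K*\mathcal K'=\mathrm{mult}_!(\mathcal K\boxtimes\mathcal K')$. Dimensions of groups and of Schubert cells are complex dimensions.

Each Bruhat cell $BwB$ is homotopy equivalent to the diagonal torus. Let $\mathcal L$ be its universal local system, with fibre $k[t_1^{\pm1},\dots,t_n^{\pm1}]$. Put $\delta=\mathcal L_B[2\dim B]$. Let $\mathcal S_s$ and $\mathcal N_s$ be the $!$- and $*$-extensions of $\mathcal L_{BsB}[2\dim B+1]$.

We use the following theorem of Taylor [Ta] (see also [EE]), pulled back from $G/U$ to $G$.

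**(T)** *The object $\delta$ is a unit for convolution of complexes that are locally constant on Bruhat cells, and $\mathcal N_s*\mathcal S_s\cong\delta$. There are objects $\Xi_s$ with exact triangles*
$$\mathcal S_s\to\Xi_s\to\delta,\qquad\delta\to\Xi_s\to\mathcal N_s.\tag{5}$$
*Convolutions of the $\Xi_s$ have no morphisms of nonzero cohomological degree between them. The additive category they generate is monoidally equivalent to Bott–Samelson bimodules over $k[t_1^{\pm1},\dots,t_n^{\pm1}]=\operatorname{End}(\delta)$.*

Setting $t_i=1+x_i$, we obtain a monoidal functor $u\mapsto\mathcal T_u$ from our Bott–Samelson bimodules to complexes on $G$, with $\mathcal T_{B_s}=\Xi_s$. We keep the same notation for the pullback of a complex along any map to $G$.

### The space

A *filtration* $\xi$ of $\mathbb C^n$ is an increasing family of subspaces indexed by a real *height* $h$. Filtrations correspond to Hermitian matrices: the step at $h$ is spanned by the eigenvectors with eigenvalue at most $h$. This topologizes the set of filtrations, and $G$ acts on it continuously.

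If $g\xi=\xi$, the *joint spectrum* of $(g,\xi)$ is the multiset of the $n$ points $(z,h)\in\mathbb C^*\times\mathbb R$ such that $z$ is an eigenvalue of $g$ on $\operatorname{gr}_h\xi$. It varies continuously. For a locally closed semialgebraic set $Y\subset\mathbb C^*\times\mathbb R$, put
$$M(Y)=\{(g,\xi): g\xi=\xi\text{ and the joint spectrum lies in }Y\}.$$
This is a locally compact semialgebraic space with a map to $G$.

Let
$$A=\{3<|z-1|<4\},\qquad\gamma=\{z\in A:|z+1|=3,\ \operatorname{Im}z>0\},$$
and put $A_j=(-1)^jA$ and $\gamma_j=(-1)^j\gamma$. Three properties matter.

- Every ray from $0$ meets the annulus $A_j$ in an open interval.
- The arc $\gamma_j$ cuts $A_j$ into an open disc.
- The arc $\gamma_j$ lies in the boundary of $A_{j+1}$, away from $\gamma_{j+1}$.

Define
$$Y_N=\bigcup_{j=1}^NA_j\times\{j\}\ \cup\ \bigcup_{j=1}^{N-1}\gamma_j\times[j,j+1].$$
Let $Y_N'$ be its preimage under $(z,h)\mapsto(z^p,h)$.

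The set $Y_N$ is designed to produce a Jordan block. It is the union of the open 2-cells $e_j=(A_j\setminus\gamma_j)\times\{j\}$ and $b_j=\gamma_j\times(j,j+1)$, and the open 1-cells $\gamma_j\times\{j\}$ and $\gamma_j\times\{j+1\}$. The cells $b_j$ and $\gamma_j\times\{j+1\}$ occur only for $j<N$.

Take coefficients in the universal local system of $\mathbb C^*$. Up to units, the coboundaries of the 1-cells are $(t-1)e_j+b_j$, where $b_N=0$, and $b_j+e_{j+1}$. Hence
$$H^2_c(Y_N;\mathcal L)=k[t^{\pm1}]/(t-1)^N,\quad\text{generated by }e_1.\tag{6}$$

### Cutting up the space

Let $\mu=(\mu_1,\dots,\mu_r)$ be nonnegative integers with sum $n$. Let $M_\mu(Z_1,\dots,Z_r)$ be the space of the following data:

- an element $g\in G$;
- a $g$-stable flag $V_\bullet$ with $\dim V_j/V_{j-1}=\mu_j$;
- for each $j$, a $g$-stable filtration of $V_j/V_{j-1}$ with joint spectrum in $Z_j$.

Call $Z\subset\mathbb C^*\times\mathbb R$ a *band* if every vertical line meets it in the empty set or a half-open interval, with the closed end always on the same side. We also call $Z$ a band if the same holds for the radial rays $\{(\rho z,h):\rho>0\}$.

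**Lemma 4.1.**

(a) *Let $Z_j=Z'\sqcup Z''$, with one part closed in $Z_j$. Suppose that $Z'$ lies entirely below $Z''$, or that their projections to $\mathbb C^*$ are disjoint. Then $M_\mu(\dots,Z_j,\dots)$ is stratified, over $G$, by the spaces $M_{\mu'}(\dots,Z',Z'',\dots)$, where $\mu'$ runs over the ways of splitting $\mu_j$ in two.*

(b) *If $Z_j$ is a band and $\mu_j>0$, then $R\Gamma_c(M_\mu(Z_1,\dots,Z_r);\mathcal T_u)=0$.*

*Proof.* (a) The number of spectral points in the closed part is upper semicontinuous. Its level sets are the strata. On a stratum, the points in $Z'$ determine a continuously varying $g$-stable subspace of $V_j/V_{j-1}$. It is a step of the filtration in the first case, and a sum of generalized eigenspaces in the second.

The filtration is equivalent to the pair of filtrations it induces on this subspace and on the quotient. In the second case, this is because a stable filtration splits along generalized eigenspaces.

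(b) By base change we may fix the flag $V_\bullet$. Consider the space of all the data with this flag and with no condition on the $j$-th spectrum. We define a flow on it.

For a vertical band, translate the heights of the $j$-th filtration. For a radial band, choose a basis adapted both to $V_\bullet$ and to the standard flag. Multiply $g$ on the right by the one-parameter group that scales the basis vectors of the $j$-th block by positive reals. This group lies in $B$.

In both cases $g$ stays in one Bruhat cell, so $\mathcal T_u$ is locally constant along flow lines. The flow has a global section, given by fixing the sum of the heights, or $|\det|$, on the $j$-th block. Each flow line meets $M_\mu$ in an intersection of half-open intervals closed on the same side. This is empty or half-open, so its compactly supported cohomology with locally constant coefficients vanishes. Apply base change again. ∎

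**Proposition 4.2.** *Let $Y$ be $Y_N$ or $Y_N'$. For Bott–Samelson $u$, the cohomology $H_c^*(M(Y);\mathcal T_u)$ is concentrated in degree $0$ and has dimension $\dim F_N(u)$.*

*Proof.* Cut $Y_N$ by height into the parts over $(j-1,j]$. Cut each part into $A_j\times\{j\}$ and, for $j>1$, the band $\gamma_{j-1}\times(j-1,j]$. By Lemma 4.1, only the strata $M_\mu(A_1\times\{1\},\dots,A_N\times\{N\})$ contribute.

The complement of $A_j$ in $\mathbb C^*$ consists of two radial bands. So by Lemma 4.1 again, we may replace each $A_j$ by $\mathbb C^*$. The same argument applies to $Y_N'$. In both cases our complex is an iterated extension of the complexes
$$R\Gamma_c\big(\{(g,V_\bullet):gV_\bullet=V_\bullet,\ V_\bullet\in C\};\mathcal T_u\big).\tag{7}$$
Here $\mu$ has $N$ parts, and $C$ runs over the Schubert cells in the variety of flags of type $\mu$.

Let $C=U_C\cdot V^0$, where $U_C\subset U$ acts simply transitively, and let $P$ be the stabilizer of $V^0$. The space in (7) is $U_C\times P$, with $g=yqy^{-1}$. The stalk of $\mathcal T_u*k_C$ at $V^0$ is also computed on $U_C\times P$, with $g=qy^{-1}$. In both cases the complex is locally constant along the contractible factor $U_C$, so it is pulled back from $P$. Therefore (7) is that stalk.

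Put $D_C=k_C[\dim C]$, so that $\delta*D_C=D_C$. For a simple reflection $s$ there are three cases.

1. $BsB\cdot C$ is a cell $C'$ of dimension one greater. Then $\mathcal S_s*D_C=D_{C'}$. By (5), $\Xi_s*D_C$ is an extension of $D_C$ and $D_{C'}$.
2. $C$ arises in this way from a smaller cell $C'$. Then $\mathcal N_s*D_C=D_{C'}$, and the same conclusion holds.
3. $BsB\cdot C=C$. Since $R\Gamma_c(G;\mathcal S_s)=k[-1]$, we get $\mathcal S_s*D_C=D_C[-1]$, and so $\mathcal N_s*D_C=D_C[1]$. By (5), $\Xi_s*D_C=E\otimes D_C$, where $E$ has Euler characteristic zero and lies both in degrees $\{0,1\}$ and in degrees $\{-1,0\}$. So $E=0$.

Thus $\mathcal T_u*D_C$ is an iterated extension of objects $D_{C'}$. It follows that (7) lies in degree $0$, with dimension the multiplicity of $D_C$ in $\mathcal T_u*D_C$.

As $\mu$ varies, the cells are indexed by the standard basis of $(\mathbb Z^N)^{\otimes n}$. Identify $[D_C]$ with $(-1)^{\dim C}$ times its basis vector. The three cases say that $\Xi_s$ acts as $1-s$. So the total dimension for $u=B_{s_1}\cdots B_{s_l}$ is the trace of $\prod(1-s_i)$ on $(\mathbb Z^N)^{\otimes n}$. This is the MOY evaluation at $q=1$. ∎

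Write $\Phi_N(u)=H^0_c(M(Y_N);\mathcal T_u)$ and $\Phi_N'(u)=H^0_c(M(Y_N');\mathcal T_u)$.

**Proposition 4.3.** *There are natural isomorphisms $F_N\cong\Phi_N$ on Bott–Samelson bimodules. They identify the quotient map $F_{N+1}\to F_N$ with restriction to the closed subspace $M(Y_N)\subset M(Y_{N+1})$.*

*Proof.* We have $\Phi_N(1)=H_c^{2\dim B}(\Omega;\mathcal L)$, where $\Omega=\{(g,\xi)\in M(Y_N):g\in B\}$.

Record the diagonal entries $z_i$ of $g$, and the heights $h_i$ that $\xi$ induces on the quotients of the standard flag. This gives a semialgebraic map $\Omega\to Y_N^n$, which need not be continuous. The filtrations with given $h_i$ form one $U$-orbit. For each of them, the possible $g$ form a coset of its stabilizer in $U$. So every fibre has real dimension $2\dim U$.

Let $Y^n_{reg}\subset Y_N^n$ be the open set where the $z_i$ are distinct. Its complement has real dimension less than $2n$. So the part of $\Omega$ over the complement has real dimension less than $2\dim B$. The part over $Y^n_{reg}$ is open, and diagonalizing $g$ identifies it with $U\times Y^n_{reg}$. We obtain a surjection
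$$H_c^{2n}(Y^n_{reg};\mathcal L)\to\Phi_N(1).$$

The fibres of $Y_N\to\mathbb C^*$ are finite unions of points and compact intervals. Hence $Y_N^n\setminus Y^n_{reg}$ maps to a set of real dimension at most $2n-2$ in $(\mathbb C^*)^n$, with fibres whose compactly supported cohomology lies in degree $0$. Its own compactly supported cohomology therefore vanishes above degree $2n-2$. By (6),
$$H_c^{2n}(Y^n_{reg};\mathcal L)=H_c^{2n}(Y_N^n;\mathcal L)=R/(x_1^N,\dots,x_n^N).$$

Since $\dim\Phi_N(1)=N^n$, the surjection is an isomorphism. Now apply Lemma 2.2 with the generator $e_1^{\otimes n}$, which is compatible with restriction. ∎

## 5. Proof of the collapse

### The geometric rotation

Let
$$M^{(l)}=\{(g_1,\dots,g_l,\xi):(g_1\cdots g_l,\xi)\in M(Y_N)\}.$$
By base change,
$$H_c^*(M^{(l)};\mathcal T_{u_1}\boxtimes\dots\boxtimes\mathcal T_{u_l})=\Phi_N(u_1\cdots u_l).$$
Consider the homeomorphism
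$$(g_1,\dots,g_l,\xi)\longmapsto(g_l,g_1,\dots,g_{l-1},g_l\xi).\tag{8}$$
Its $l$-th power is the identity, because $g_1\cdots g_l$ fixes $\xi$.

For $l=2$, it gives natural isomorphisms $\sigma'_{u,v}:F_N(uv)\to F_N(vu)$, compatible as $N$ varies. The maps (8) are compatible with multiplying adjacent $g_i$. So for general $l$ the induced map is $\sigma'_{u_1\cdots u_{l-1},u_l}$, and the case $l=3$ shows that $\sigma'$ satisfies (1).

We must compare $\sigma'$ with the rotation $\sigma$ of foams.

**Lemma 5.1.** *There is a unit $r\in\hat R=k[[x_1,\dots,x_n]]$ such that $\sigma'_{u,v}=\sigma_{u,v}\circ F_N(\mathrm{id}_u\otimes\eta_v)$, where $\eta_v(m)=rmr^{-1}$.*

*Proof.* Let $Q=\operatorname{Frac}\hat R$. Over $Q$, Bott–Samelson bimodules split into the pairwise non-isomorphic simple bimodules $Q_w$, $w\in W$, in which $m\cdot f=w(f)m$. In particular, for each nonzero $f\in\operatorname{Hom}(1,u)$ some composite $gf\in R$ is nonzero.

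So the subspaces $I_N(u)$, which are graded, decreasing and of finite codimension, have zero intersection. Hence $\varprojlim F_N(u)$ is the completion of $\operatorname{Hom}(1,u)$ with respect to degree.

In the limit, $\sigma^{-1}\sigma'$ is a continuous natural automorphism of the completion of $\operatorname{Hom}(1,uv)=\operatorname{Hom}(u^\vee,v)$. By Yoneda's lemma, it is composition with an automorphism $\eta_v$ of the completion of $v$, natural in $v$. Both $\sigma$ and $\sigma'$ satisfy (1), so $\eta_{vv'}=\eta_v\otimes\eta_{v'}$.

By naturality, $\eta$ acts on all copies of $Q_w$ by one scalar $\eta_w$, and $\eta_{ww'}=\eta_w\,w(\eta_{w'})$. Hilbert's Theorem 90 gives $r\in Q^\times$ with $\eta_w=r/w(r)$. It remains to make $r$ a unit.

The completed endomorphism ring of $B_s$ is $\hat R\otimes_{\hat R^s}\hat R$. Its two projections to $\hat R$ agree modulo the root $\alpha_s$. So $\eta_s$ is a unit congruent to $1$ modulo $\alpha_s$. In particular, the divisor of $r$ is $W$-invariant.

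The extension $\hat R^W\subset\hat R$ is étale away from the walls $x_i=x_j$. If $p=2$, the ramification index along a wall is $1$, since $\Delta$ is invariant. If $p$ is odd, the index is $2$. In that case the order $m$ of $r$ along $\alpha_s$ is even, since $\eta_s\equiv(-1)^m$.

In both cases the divisor of $r$ is pulled back from $\hat R^W$. This is a power series ring, hence factorial. Dividing $r$ by a suitable element of $Q^W$ makes it a unit and leaves the $\eta_w$ unchanged. ∎

Let $X$ be a bounded complex of Bott–Samelson bimodules, and let $\tau'$ be the action on $F_N(X^p)$ defined by $\sigma'$. Let $\rho_j$ be the chain automorphism given by right multiplication by $r$ on the $j$-th factor. Naturality gives $\tau\rho_{p-1}=\rho_p\tau$. So by Lemma 5.1,
$$\tau'=\tau\rho_{p-1}\rho_p^{-1}=\rho_p\,\tau\,\rho_p^{-1}.\tag{9}$$
The two $C_p$-complexes are therefore isomorphic.

### Localization

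We use Smith's localization theorem in the following form. Let $C_p$ act semialgebraically on a locally compact semialgebraic set, with a bounded equivariant complex of sheaves. Then restriction to the fixed set induces an isomorphism on the Tate cohomology of $R\Gamma_c$. Indeed, the free part has a finite stratification by sets $C_p\times S_i$, and $R\Gamma_c$ of such a stratum is induced from the trivial group.

**Proposition 5.2.** *For every bounded complex $X$ of Bott–Samelson bimodules and every $m$,*
$$\dim\hat H^m(X)=\dim H(\Phi_N'(X)).$$

*Proof.* There is a filtered complex of sheaves $\mathcal K$ on $G$ with $\operatorname{gr}^i\mathcal K\simeq\mathcal T_{X^i}[-i]$, whose connecting maps are the differentials of $X$. It is built by iterated cones. The obstructions vanish because $d^2=0$ and, by (T), there are no morphisms of negative degree.

Let $C_p$ act on $M^{(p)}$ by (8), and put $\mathcal C=R\Gamma_c(M^{(p)};\mathcal K^{\boxtimes p})$. This is a filtered $C_p$-complex. By Proposition 4.2, $\operatorname{gr}^i\mathcal C$ has cohomology only in degree $i$.

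Such a complex is equivariantly quasi-isomorphic to the first page of its spectral sequence. Indeed, the subcomplex with terms $\{c\in\mathrm{Fil}^i\mathcal C^i:dc\in\mathrm{Fil}^{i+1}\}$ maps quasi-isomorphically to both. By Proposition 4.3, that page is $F_N(X^p)$ with the action $\tau'$. So by (9), the Tate cohomology of $\mathcal C$ is $\hat H^*(X)$.

A point of $M^{(p)}$ is fixed exactly when all the $g_i$ equal one element $g$ with $g\xi=\xi$. The condition $(g^p,\xi)\in M(Y_N)$ then says that $(g,\xi)\in M(Y_N')$. So the fixed set is $M'=M(Y_N')$, and the complex restricts to $\mathcal K^{\otimes p}$ with the cyclic action.

The same space and complex arise as the fixed set of the cyclic permutation of $(M')^p$. Applying localization twice gives
$$\hat H^*(C_p;\mathcal C)\cong\hat H^*\big(C_p;R\Gamma_c(M';\mathcal K^{\otimes p})\big)\cong\hat H^*\big(C_p;R\Gamma_c(M';\mathcal K)^{\otimes p}\big).$$

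By Proposition 4.2, $R\Gamma_c(M';\mathcal K)$ is quasi-isomorphic to $H=H(\Phi_N'(X))$. A homogeneous basis of $H$ splits $H^{\otimes p}$ into free modules and $\dim H$ trivial modules. So each Tate group has dimension $\dim H$. ∎

*Proof of Theorem 3.3.* First let $X$ be a complex of Bott–Samelson bimodules. The functors $F_{J_N^{\,p}}$ and $\Phi'_N$ have the same dimension on each object.

For a two-term complex $f:u\to v$, the spectral sequence $E_r$ has only two nonzero columns, so $E_{p+1}=E_\infty$. Lemma 3.2 and Proposition 5.2 then show that $F_{J_N^{\,p}}(f)$ and $\Phi_N'(f)$ have the same rank. Applying this to each differential of $X$ gives
$$\dim H(F_{J_N^{\,p}}(X))=\dim H(\Phi_N'(X))=\dim\hat H^m(X).$$
The left side is the dimension of $E_{p+1}$ in total degree $m$. So there are no further differentials.

Now let $X$ be any bounded complex of webs from $\lambda$ to $\lambda$. Let $\iota_\lambda$ and $\pi_\lambda$ denote $R$ as an $(R,R^\lambda)$-bimodule and as an $(R^\lambda,R)$-bimodule. Then $\pi_\lambda\iota_\lambda$ is a direct sum of copies of $1_\lambda$. Rotation gives an equivariant isomorphism
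$$F_N\big((\iota_\lambda X\pi_\lambda)^p\big)\cong F_N\big((\pi_\lambda\iota_\lambda X)^p\big),$$
and $F_N(X^p)$ is an equivariant direct summand of the right side.

Insert $\pi_\nu\iota_\nu$ between the vertices of each web. This exhibits each term of $\iota_\lambda X\pi_\lambda$ as a summand of a sum of products of bimodules $R\otimes_{R^\nu}R$. These are summands of Bott–Samelson bimodules, by the square isomorphism and induction on the block sizes.

So $\iota_\lambda X\pi_\lambda$ becomes a Bott–Samelson complex after adding a complex with zero differential. Collapse of a spectral sequence passes to direct summands. ∎

This completes the proof of Theorem A.

## 6. HOMFLY-PT homology

Theorem B follows from Theorem A and the next lemma, on dividing by $N$ and letting $N\to\infty$. The lemma uses Rasmussen's bicomplex [Ra]. We include a proof because we need it in characteristic $p$.

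**Lemma 6.1.** *For a knot $K$, $\ \dim KR_N(K)=N\dim\overline{HHH}(K)+O(1)$ as $N\to\infty$.*

*Proof.* Hochschild homology $HH_*(R^\lambda;u)$ is a trace with values in modules over $HH_*(R^W)$, the algebra of differential forms on $R^W$. This algebra contains
$$\omega=\sum_ix_i^N\,dx_i=\sum_j(-1)^{j-1}\mathsf h_{N+1-j}\,d\mathsf e_j,$$
where $\mathsf h$ and $\mathsf e$ denote the complete and elementary symmetric polynomials. So the homology of multiplication by $\omega$ is also a trace.

On $1_\lambda$ we get a tensor product of Koszul complexes. For a block of size $a$, it is the Koszul complex of $\mathsf h_N,\dots,\mathsf h_{N-a+1}$. Its homology is $H^*(Gr(a,N))$, in top degree.

By the circle principle, the homology is always in top degree and has dimension $\dim F_N(u)$. By Lemma 2.2, it is naturally isomorphic to $F_N$ on Bott–Samelson bimodules. Hence, if $X$ is the Rouquier complex of a braid closing to $K$, the bicomplex $(HH_*(R;X),d,\omega)$ computes $KR_N(K)$.

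Its $d$-homology is unreduced HOMFLY-PT homology. Put $x=x_1$ and $h=\dim\overline{HHH}(K)$. Both the chain groups and the $d$-homology are free over $k[x]$, the latter of rank $2h$. The argument of [Ra, §2] gives this over any field: all relations involve only differences of variables, and one Koszul relation is redundant.

Transfer the total differential to this free module of rank $2h$. Every term of the new differential involves $\omega$ at least once, and the degrees of the generators do not depend on $N$. So all its matrix entries are divisible by $x^{N-c}$, with $c$ independent of $N$.

On the other hand, its homology $KR_N(K)$ is killed by $x^N$. By Smith normal form, that homology is a sum of $h$ modules $k[x]/x^m$ with $N-c\le m\le N$. ∎

## References

- [AHM] A. Alishahi, K. Hendricks, C. Y. Mak, *Symmetries of symplectic Khovanov–Rozansky homology*, arXiv:2611.23437.
- [BLM] E. Bao, T. Lawson, C. Y. Mak, *Localization of Lagrangian Floer homology for $\mathbb Z_p$-actions*, arXiv:2610.14468.
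- [BPS] M. Borodzik, W. Politarczyk, M. Silvero, *Khovanov homotopy type, periodic links and localizations*, arXiv:1807.08795.
- [BPY] M. Borodzik, W. Politarczyk, R. Yozgyur, *Khovanov–Rozansky $\mathfrak{sl}_N$-homology for periodic links*, arXiv:2209.11948.
- [BT] R. Bezrukavnikov, K. Tolmachov, *Monodromic model for Khovanov–Rozansky homology*, J. Reine Angew. Math. (2022).
- [C] J. Cornish, *Sutured annular Khovanov homology and two periodic braids*, arXiv:1606.03034.
- [EE] J. Eberhardt, A. Eteve, *Universal Koszul duality for Kac–Moody groups*, arXiv:2408.14716.
- [KRW] M. Khovanov, L.-H. Robert, E. Wagner, *A foamy approach to Soergel bimodules*, arXiv:2603.22957.
- [KS] M. Kashiwara, P. Schapira, *Sheaves on Manifolds*, Springer, 1990.
- [La] G. Laumon, *Correspondance de Langlands géométrique pour les corps de fonctions*, Duke Math. J. 54 (1987).
- [LT] R. Lipshitz, D. Treumann, *Noncommutative Hodge-to-de Rham spectral sequence and the Heegaard Floer homology of double covers*, arXiv:1203.2963.
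- [LW] A. Lobb, L. Watson, *A refinement of Khovanov homology*, arXiv:1908.00082.
- [QR1] H. Queffelec, D. Rose, *The $\mathfrak{sl}_n$ foam 2-category*, Adv. Math. 302 (2016).
- [QR2] H. Queffelec, D. Rose, *Sutured annular Khovanov–Rozansky homology*, arXiv:1506.08188.
- [QRS] H. Queffelec, D. Rose, A. Sartori, *Annular evaluation and link homology*, arXiv:1802.04131.
- [Ra] J. Rasmussen, *Some differentials on Khovanov–Rozansky homology*, Geom. Topol. 19 (2015).
- [RW] L.-H. Robert, E. Wagner, *A closed formula for the evaluation of $\mathfrak{sl}_N$-foams*, arXiv:1702.04140.
- [SS] P. Seidel, I. Smith, *Localization for involutions in Floer cohomology*, Geom. Funct. Anal. 20 (2010).
- [SZ] M. Stoffregen, M. Zhang, *Localization in Khovanov homology*, arXiv:1810.04769.
- [Ta] J. Taylor, *Universal monodromic tilting sheaves*, arXiv:2305.03033.
- [Tr] D. Treumann, *Smith theory and geometric Hecke algebras*, Math. Ann. 375 (2019).
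- [Z] M. Zhang, *A rank inequality for the annular Khovanov homology of 2-periodic links*, arXiv:1707.03279.
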